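\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sblem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}
\newtheorem{sbpara}[subsubsection]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{On the goodness of Hodge metrics and harmonic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Hodge metrics on the graded Hodge bundles of a variation of Hodge structure with unipotent local monodromy are good in the sense of Mumford, in any rank and over a base of any dimension. We prove the same for tame nilpotent harmonic bundles with trivial parabolic structure, and we determine which subquotients of the Hodge filtration have a good Hodge metric.
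\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnote[0]{Primary 14D07; Secondary 32G20, 53C07.}

\section{Introduction}

\begin{para}
Mumford \cite{Mu} introduced good metrics, and proved that the invariant metrics on automorphic vector bundles are good on smooth toroidal compactifications. In this paper, we settle the question whether his theorem holds for the Hodge bundles of an arbitrary polarized variation of Hodge structure with unipotent local monodromy. We also treat harmonic bundles.
\end{para}

\begin{para}
Let $X$ be a complex manifold, $D$ a divisor with simple normal crossings, $\bar E$ a holomorphic vector bundle on $X$, and $h$ a Hermitian metric on its restriction to $X\smallsetminus D$. Let $H$ be the matrix of $h$ in a local holomorphic frame of $\bar E$. Recall that $h$ is called {\it good} if $H$ and $H^{-1}$ have logarithmic growth along $D$, and if the entries of $H^{-1}\partial H$ and their differentials are bounded for the Poincar\'e metric. Burgos Gil, Kramer and K\"uhn \cite{BKK} construct arithmetic characteristic classes for a variant, the {\it log-singular} metrics, in which derivatives of all orders are controlled. In \ref{defgood} we define {\it strongly good} metrics. They are both good and log-singular.
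\end{para}

\begin{para}\label{history}
The singularities of the Chern forms of Hodge bundles were studied over curves in \cite{Z} and \cite{P}. In higher dimension, Cattani, Kaplan and Schmid (\cite{CKS}, Section 5) and Koll\'ar \cite{Ko} proved that these forms represent the Chern classes of the canonical extensions; see also \cite{GG}. The estimates in \cite{CKS} bound the connection and the curvature in the Hodge norm, that is, after conjugation by an unbounded matrix. This gives goodness for line bundles. In higher rank it does not bound the matrix entries in Mumford's definition, and Theorem \ref{thm4} below shows that the difference is a real one. For uniformizing variations on Shimura varieties one can use Mumford's theorem itself (see for example \cite{MVZ}). As far as we know, the general case has remained open.

Let $V$ be a polarized variation of (real or complex) Hodge structure on $X\smallsetminus D$ with unipotent local monodromy, and let $\bar V$ be Deligne's canonical extension. The Hodge filtration extends to a filtration $\bar F$ of $\bar V$ by subbundles (\cite{Sc}, \cite{De}). Put $\bar E^p=\bar F^p/\bar F^{p+1}$.
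\end{para}

\begin{thm}\label{thm1}
For every $p$, the Hodge metric on $\bar E^p$ is strongly good.
\end{thm}

For example, let $A_1,\dots,A_n$ be positive semidefinite real symmetric matrices with positive definite sum. For the corresponding nilpotent orbit of weight one, the theorem implies that the matrices $(\sum_i y_iA_i)^{-1}y_jA_j$ are bounded for $y_1,\dots,y_n>0$. Their boundedness in the Hodge norm is evident. The boundedness of their entries is a theorem on weighted least squares (see \cite{St}).

\begin{para}
We obtain Theorem \ref{thm1} as a special case of a result on harmonic bundles. Let $(E,\theta,h)$ be a tame nilpotent harmonic bundle on $X\smallsetminus D$ with trivial parabolic structure (\cite{Si}, \cite{M1}; see \ref{defharm} for a review). Its underlying $C^\infty$ bundle has two natural holomorphic extensions to $X$: the logarithmic Higgs bundle $\bar E$, and Deligne's extension $\bar V$ of the associated flat bundle. A variation of Hodge structure as in \ref{history} gives such a harmonic bundle, with $\bar E=\bigoplus_p\bar E^p$ an orthogonal sum. If $X$ is projective, every semisimple local system on $X\smallsetminus D$ with unipotent local monodromy comes from such a harmonic bundle (\cite{M2}).
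\end{para}

\begin{thm}\label{thm2}
The harmonic metric $h$ is strongly good on $\bar E$.
\end{thm}

The proof also compares the two extensions.

\begin{thm}\label{thm3}
The identity map of the underlying $C^\infty$ bundle extends to an isomorphism $\bar V\cong\bar E$ of continuous vector bundles on $X$. In holomorphic frames, its matrix and the inverse matrix are bounded together with all their derivatives by the Poincar\'e vector fields (\ref{defB}).
\end{thm}

In the situation of \ref{history}, this says in particular that the Hodge decomposition extends to a continuous decomposition of $\bar V$. From Theorem \ref{thm1} and Theorem \ref{thm3} we deduce the following.

\begin{thm}\label{thm4}
In the situation of \ref{history}, let $p<p'$. The following conditions are equivalent.

{\rm (i)} The Hodge metric on $\bar F^p/\bar F^{p'}$ is good.

{\rm (ii)} It is strongly good.

{\rm (iii)} For $p<k<p'$, the Higgs field $\bar E^k\to\bar E^{k-1}\otimes\Omega^1_X(\log D)$ has no pole.

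\noindent
In particular, the Hodge metric on $\bar V$ is good if and only if the local monodromy is trivial.
\end{thm}

\begin{para}
The known norm estimates say that $H$ is bounded after multiplication on {\it both} sides by a diagonal matrix $\Delta^{-1/2}$. Our main point is that $H$ is already bounded after multiplication on {\it one} side by $\Delta^{-1}$ (Proposition \ref{oneside}). To prove this, we express $H$ through the Pl\"ucker coordinates of an orbit of lattices. These are polynomials in the logarithms of the coordinates, and their degrees can be bounded by calculations in one variable.

The recovery of a harmonic metric from a factorization of a loop is classical; see \cite{Du}. The limit lattice which we use is the analogue of the naive limit of a Hodge filtration (\cite{KP}). The lower bound for the denominator uses the degeneration of monodromy operators to their associated SL(2)-orbit, which goes back to \cite{CKS} and Deligne, in the purely linear form given in \cite{K}, Section 3.3.

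By Theorem \ref{thm1} and Theorem \ref{thm2}, the theory of \cite{BKK} applies to these bundles. We do not treat harmonic bundles whose Higgs residues have non-zero eigenvalues or whose parabolic structure is non-trivial.
\end{para}

\section{Good metrics and harmonic bundles}

\subsection{Definitions}

\begin{sbpara}\label{defB}
All our statements are local. We assume that $X$ is a polydisc with coordinates $q=(q_1,\dots,q_m)$ and that $D=\{q_1\cdots q_n=0\}$ with $n\ge1$. We shrink $X$ freely, and limits are taken as $q\to0$. For $1\le j\le n$ put
$$X_j=\{q_1=\dots=q_j=0\},\qquad y_j=-\log|q_j|^2,\qquad t_j=y_j/y_{j+1}\quad(y_{n+1}=1).$$
For $k\in\Z^n$ write $t^k=\prod_jt_j^{k_j}$. Let $\Sigma$ be the sector $y_1\ge\dots\ge y_n\ge1$. The $n!$ sectors obtained by reordering the coordinates cover $X\smallsetminus D$.

The {\it Poincar\'e vector fields} are
$$\delta_j=y_jq_j\,\partial/\partial q_j\quad(j\le n),\qquad \delta_j=\partial/\partial q_j\quad(j>n),$$
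and their complex conjugates. Let $\cB$ (resp. $\cB_\Sigma$) be the class of $C^\infty$ functions on $X\smallsetminus D$ (resp. on $\Sigma$) which are bounded together with all their iterated derivatives by these vector fields. We allow values in a Banach space.

These classes are stable under sums, products, conjugation and the Poincar\'e vector fields. If an operator-valued member has a bounded inverse, the inverse is a member. Since $\delta_jy_j=\bar\delta_jy_j=-y_j$, we have $1/t_j\in\cB_\Sigma$ and $q_jy_j^k\in\cB$ for all $k$. Hence $\cB$ contains all functions which are $C^\infty$ on $X$.
\end{sbpara}

\begin{sbpara}\label{defgood}
For a metric $h$ and a holomorphic frame $v_1,\dots,v_r$ of $\bar E$, put $H_{ab}=h(v_b,v_a)$. We say $h$ is {\it strongly good} if, at every point of $D$ and in any coordinates as above, the following hold.

(i) $H$ and $H^{-1}$ are bounded by a power of $y_1\cdots y_n$.

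(ii) $H^{-1}\delta_jH\in\cB$ for $1\le j\le m$.

\noindent
This does not depend on the frame.

Consider the forms whose coefficients, in the coframe dual to the Poincar\'e vector fields, belong to $\cB$. They are stable under $\partial$ and $\bar\partial$, and (ii) says that the entries of $H^{-1}\partial H$ are of this kind. By (i), (ii) and $H=H^*$, all Poincar\'e derivatives of $H$ and $H^{-1}$ have logarithmic growth. Hence a strongly good metric is good and log-singular.
\end{sbpara}

\begin{sblem}\label{crit}
Assume that $H=B\Delta$ on $\Sigma$, where $B,B^{-1}\in\cB_\Sigma$ and $\Delta$ is a diagonal matrix whose entries have the form $t^k$. Then {\rm (i)} and {\rm (ii)} of \ref{defgood} hold on $\Sigma$.
\end{sblem}

\begin{proof}
(i) is clear. Since $H$ is Hermitian, we also have $H=\Delta B^*$. Hence
$$H^{-1}\delta_jH=(B^*)^{-1}(\Delta^{-1}\delta_j\Delta)B^*+(B^*)^{-1}\delta_jB^*,$$
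and $\Delta^{-1}\delta_j\Delta$ is constant.
\end{proof}

\begin{sblem}\label{mono}
Let $P(y,q)$ be a polynomial in $y_1,\dots,y_n$ whose coefficients are holomorphic functions on $X$ with values in a Banach space. Let $k\in\Z^n$. Assume that for every $j$ and every $q\in X_j$, the total degree of $P(\,\cdot\,,q)$ in $y_1,\dots,y_j$ is at most $k_j$. Then, with $y_j=-\log|q_j|^2$, we have
$$t^{-k}P(y,q)\in\cB_\Sigma,\qquad t^{-k}\bigl(P(y,q)-P(y,0)\bigr)\to0\quad\text{on }\Sigma.$$
\end{sblem}

\begin{proof}
We may assume $P=f(q)y^\alpha$. Put $|\alpha|_j=\alpha_1+\dots+\alpha_j$. Then
$$t^{-k}y^\alpha=\prod_jt_j^{|\alpha|_j-k_j}.$$
If all exponents are $\le0$, both assertions are clear.

Otherwise let $j$ be the first index with $|\alpha|_j>k_j$. Then $f$ vanishes on $X_j$, so $f=\sum_{i\le j}q_if_i$ with $f_i$ holomorphic. Since $y_i=t_i\cdots t_n$, for $i\le j$ and a large integer $c$ the function $t^{-k}y^\alpha y_i^{-c}$ is a monomial in $1/t_1,\dots,1/t_n$. Since $q_iy_i^c$ belongs to $\cB$ and tends to $0$, the lemma follows.
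\end{proof}

\subsection{Limits of harmonic bundles}

We review the results of Mochizuki which we use. For variations of Hodge structure, the corresponding results go back to \cite{Sc}, \cite{CK} and \cite{CKS}.

\begin{sbpara}\label{defharm}
Let $(E,\theta)$ be a Higgs bundle of rank $r$ on $X\smallsetminus D$ with a metric $h$. Let $\partial_E+\bar\partial_E$ be the Chern connection and $\theta^*$ the adjoint of $\theta$. It is a {\it harmonic bundle} if
$$\nabla^\la=\partial_E+\bar\partial_E+\la^{-1}\theta+\la\theta^*$$
is flat for all $\la\in\C^\times$. Write $\theta=\sum_{j\le n}\theta_j\,dq_j/q_j+\sum_{j>n}\theta_j\,dq_j$. It is {\it tame} if the characteristic polynomials of the $\theta_j$ extend holomorphically to $X$, and {\it nilpotent} if moreover that of $\theta_j$ has only the root $0$ on $q_j=0$ for $j\le n$. Its {\it parabolic structure is trivial} if, on discs transversal to $D$, the orders of growth of the norms of meromorphic sections of $E$ are integers. We assume all these conditions from now on.

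The operators $\bar\partial_E+\la\theta^*$ define a holomorphic bundle $\cE$ on $\C\times(X\smallsetminus D)$. Let $\bar\cE$ be the sheaf on $\C\times X$ of its sections whose norm is locally $O(|q_1\cdots q_n|^{-\varepsilon})$ for all $\varepsilon>0$.
\end{sbpara}

\begin{sbpara}\label{facts}
The following (a)--(c) are the local freeness of the prolongation, the constancy of the weight filtrations, and their compatibility (\cite{M1}, \cite{M2}).

(a) $\bar\cE$ is a vector bundle. Its restrictions to $\la=0$ and $\la=1$ are $\bar E$ and $\bar V$. The operator $\la\nabla^\la$ has logarithmic poles on $\bar\cE$. Its residue $R_j$ is a nilpotent holomorphic endomorphism of $\bar\cE$ on $\C\times\{q_j=0\}$. The residues commute where they are simultaneously defined.

(b) On $\C\times X_j$ there is a filtration $W^{(j)}$ of $\bar\cE$ by subbundles which, at every point and for all $a_1,\dots,a_j>0$, is the monodromy filtration of $\sum_{i\le j}a_iR_i$ centered at $0$.

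(c) Near $(\la,q)=(0,0)$ there are a frame $u_1,\dots,u_r$ of $\bar\cE$ and integers $\ell_j(a)$ such that, for all $j$ and $k$, the subbundle $W^{(j)}_k$ is spanned by the restrictions of the $u_a$ with $\ell_j(a)\le k$.

Put $\ell(a)=(\ell_j(a))_j\in\Z^n$ and $N_j=R_j|_{q=0}$. Define commuting gradings $Y_j$ by $Y_ju_a=\ell_j(a)u_a$, and put $Y_0=0$.

(d) Let $0=j_0<j_1<\dots<j_e=n$ and $a_1,\dots,a_n>0$. On the fiber at $(0,0)$, let $\hat N_b$ ($1\le b\le e$) be the component of $\sum_{j_{b-1}<i\le j_b}a_iN_i$ which has degree $0$ for $Y_{j_c}$ when $c<b$, and degree $-2$ for $Y_{j_c}$ when $c\ge b$. Then there is a representation of $\SL(2)^e$ in which the $b$-th factor has lowering operator $\hat N_b$ and grading $Y_{j_b}-Y_{j_{b-1}}$.

Statement (d) concerns only the operators induced on the multigraded quotient for the filtrations $W^{(j_b)}$, so it is independent of the splitting. For nilpotent orbits it is the existence of the associated SL(2)-orbit (\cite{CKS}, Theorem 4.20; see \cite{K}, 3.3.2 (1) for the linear algebra). It applies to harmonic bundles because, by \cite{M1} and \cite{M2}, the residues are morphisms of a mixed twistor structure whose graded quotient is a nilpotent orbit.

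By (d) and the symmetry of the weights of $\SL(2)$, we have
\begin{equation}\label{trace}
\sum_a\ell_j(a)=0,\qquad \sum_a\ell_j(a)\ell_n(a)=\sum_a\ell_j(a)^2 .
\end{equation}
We denote the last sum by $2d_j$, and put $d=(d_j)_j$.
\end{sbpara}

\begin{sbpara}\label{normal}
Fix a frame $v=(v_1,\dots,v_r)$ of $\bar\cE$ on $\C\times X$. It exists since this space is Stein and contractible. We call $v$ {\it adapted} if $v_a=u_a$ on $\la=0$. Any frame becomes adapted after multiplication by a holomorphic matrix in $q$. We regard $R_j$ as a matrix by means of $v$, and extend it to $\C\times X$ independently of $q_j$. It is then nilpotent everywhere.

For $\la\ne0$, the connection $\nabla^\la$ has nilpotent residues $R_j/\la$. By the usual normal form, there is a multivalued flat frame $f$ such that
\begin{equation}\label{flat}
v=f\,\exp\Bigl(\sum_j\la^{-1}N_j\log q_j\Bigr)A,
\end{equation}
where $A$ is holomorphic and invertible on $\C^\times\times X$ and $A(\la,0)=1$. Taking residues, we have
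\begin{equation}\label{res}
R_j=A^{-1}N_jA\qquad\text{on }q_j=0.
\end{equation}

For a matrix function $P$ of $\la$, put $P^\dagger(\la)=P(-1/\bar\la)^*$. We write frames as matrices by means of an orthonormal frame of $E$. The connections $\nabla^\la$ and $\nabla^{-1/\bar\la}$ are adjoint for $h$. Hence
$$S=f^\dagger f$$
does not depend on $q$. It is holomorphic and invertible on $\C^\times$.
\end{sbpara}

\begin{sbpara}\label{twistor}
Let $\cV$ be the vector bundle on $\bP^1$ which is $\cO^r=\bar\cE|_{q=0}$ on $\C$, and whose sections near $\infty$ are the vectors $x$ such that $Sx$ is holomorphic at $\infty$. Thus $\cV$ is obtained by gluing the fibers at $q=0$ of $\bar\cE$ and of its conjugate, through the spaces of multivalued flat sections. It is the bundle $S^{\mathrm{can}}$ of \cite{M2}. The limiting mixed twistor theorem (\cite{M2}, Chapter 12) states:

(e) $W^{(n)}$ extends to a filtration of $\cV$ by subbundles, and $\gr_k\cV$ is a direct sum of copies of $\cO(k)$.
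\end{sbpara}

\section{Orbits of lattices}

\subsection{One variable}

\begin{sbpara}
Let $L=\C[[\la]]^r$, with standard basis $e_1,\dots,e_r$. Put $M=nr$ and
$$Q=\la^{-M}L/\la^{M+1}L .$$
We call a lattice $\La\subset\C((\la))^r$ {\it admissible} if $\la^ML\subset\La\subset\la^{-M}L$ and $\dim\La/\la^ML=Mr$. In this case put
$$[\La]=\la\La/\la^{M+1}L\subset Q.$$
A {\it Pl\"ucker vector} of $\La$ is a non-zero element of the line $\bigwedge^{Mr}[\La]\subset\bigwedge^{Mr}Q$. Fix a Pl\"ucker vector $\omega_0$ of $L$.

If $U$ is a product of at most $n$ matrices $\exp(-R/\la)$, where the $R$ are nilpotent endomorphisms of $L$, then $UL$ is admissible. Indeed, $\det U=1$ and the poles of $U^{\pm1}$ have order at most $M$.
\end{sbpara}

\begin{sblem}\label{lift}
Let $U$ be such a product, in which the $R$ depend polynomially on $x\in\C^k$ and holomorphically on $(\la,q)$ near $(0,0)$. Then there is a polynomial $\omega(x,q)$ in $x$, with coefficients holomorphic in $q$, which is a Pl\"ucker vector of $UL$ for all $x$ and all small $q$. For fixed $q$, such a polynomial is unique up to a constant factor.
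\end{sblem}

\begin{proof}
The space $[UL]$ is spanned by the classes of $\la^iUe_a$ ($1\le i\le2M$, $1\le a\le r$). The exterior products of $Mr$ of these vectors are mutually proportional and have no common zero. The ring $\C\{q\}[x]$ is factorial, so they are all multiples, over this ring, of one primitive vector $\omega$. Hence $\omega$ vanishes nowhere. For fixed $q$, the ratio of two such vectors is a regular function without zeros on $\C^k$, so it is constant.
\end{proof}

\begin{sbpara}
Let $W$ be a finite increasing filtration of $L$ by direct summands. We say an endomorphism $R$ of $L$ is {\it of type $W$} if $RW_k\subset W_{k-2}$ for all $k$ and $R^k:\gr^W_k\to\gr^W_{-k}$ is an isomorphism for all $k\ge0$. The last condition can be checked modulo $\la$. Put
$$\La_W=\sum_k\la^kW_k,\qquad d(W)=\frac12\sum_kk^2\,\mathrm{rank}\,\gr^W_k .$$
\end{sbpara}

\begin{sblem}\label{one}
Let $R$ be of type $W$. Let $g\in\GL_r(\C((\la)))$, put $U_s=g\exp(-sR/\la)$, and assume that $U_sL$ is admissible for all $s\in\C$. Let $\omega(s)$ be a polynomial which is a Pl\"ucker vector of $U_sL$ for all $s$.

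{\rm (1)} The degree of $\omega$ is $d(W)$. If $g=1$, its leading coefficient is a Pl\"ucker vector of $\La_W$.

{\rm (2)} If $u\in W_k+\la L$, the degree of $\omega(s)\wedge U_su$ is at most $d(W)+k$.
\end{sblem}

\begin{proof}
The primitive parts of $\gr^WL$ are free modules. A primitive element of $\gr^W_k$ lifts to an element of $W_k$ killed by $R^{k+1}$, because $W_{-k-3}=R^{k+1}W_{k-1}$. Hence $L=\C[[\la]]\otimes L_0$ for a representation $L_0$ of $\SL(2)$ whose lowering operator is $R$ and whose grading $Y$ splits $W$. Let $R^+$ be the raising operator and $w$ the action of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The identity
$$\begin{pmatrix}1&0\\x&1\end{pmatrix}
=\begin{pmatrix}1&1/x\\0&1\end{pmatrix}
\begin{pmatrix}0&-1/x\\x&0\end{pmatrix}
\begin{pmatrix}1&1/x\\0&1\end{pmatrix}$$
with $x=-s/\la$ gives
\begin{equation}\label{gauss}
U_s=\Phi_s\cdot w\,(-s)^Y\exp(-\la R^+/s),\qquad \Phi_s=g\exp(-\la R^+/s)\,\la^Y .
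\end{equation}
So $\La_s:=U_sL$ equals $\Phi_sL$ for $s\ne0$. The family extends to $s=\infty$, with value $g\la^YL=g\La_W$.

We prove (1). The degree of $\omega$ is minus the degree of the vector bundle $\la\La_s/\la^{M+1}L$ on the projective $s$-line. This degree is unchanged if $\la^{M+1}L$ is replaced by any other fixed lattice contained in all $\la\La_s$. Hence it does not depend on $g$, and we may assume $g=1$.

The leading coefficient is then a Pl\"ucker vector of the limit $\La_W$. For $c\in\C^\times$ we have $c^{-Y}\La_s=\La_{c^2s}$ and $c^{-Y}\omega_0=\omega_0$. By uniqueness, $\omega(c^2s)=c^{-Y}\omega(s)$. The weight $k$ occurs in $[\La_W]$ with multiplicity $(M-k)\,\mathrm{rank}\,\gr^W_k$. So $c^{-Y}$ multiplies the leading coefficient by $c^{2d(W)}$. This proves (1).

We prove (2). Write $u\equiv u_0$ modulo $\la L$ with $u_0\in L_0$. The weights of $u_0$ are at most $k$. By (\ref{gauss}),
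$$U_su\equiv\Phi_s\,w\,(-s)^Yu_0\pmod{\la\La_s},$$
and the class of the right hand side in $Q$ is $O(|s|^k)$ as $s\to\infty$. The exterior product with $\omega(s)$ kills $[\La_s]$. So (2) follows from (1).
\end{proof}

\subsection{Several variables}

\begin{sbpara}\label{defU}
We return to the situation of Section 2.2. Put
$$U=U_n\cdots U_1,\qquad U_j=\exp(-y_jR_j/\la).$$
The order of the factors matters, since the $R_j$ need not commute outside the strata. By Lemma \ref{lift}, with $y_1,\dots,y_n$ as independent variables, we have a Pl\"ucker vector $\omega(y,q)$ of $UL$. Normalize it by $\omega(0,0)=\omega_0$.

Let $W$ be the filtration of $L$ given by $W^{(n)}$ at $q=0$. Fix a Pl\"ucker vector $\omega_\infty$ of $\La_W$.
\end{sbpara}

\begin{sblem}\label{upper}
Let $q\in X_j$. The total degree of $\omega$ in $y_1,\dots,y_j$ is at most $d_j$. If $v$ is adapted, that of $\omega\wedge Ue_a$ is at most $d_j+\ell_j(a)$.
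\end{sblem}

\begin{proof}
Fix $y_{j+1},\dots,y_n$, and put $y_i=sa_i$ with $a_i>0$ for $i\le j$. Since $R_1,\dots,R_j$ commute on $X_j$, we have $U=g\exp(-sR/\la)$ with $g=U_n\cdots U_{j+1}$ and $R=\sum_{i\le j}a_iR_i$. By \ref{facts} (b), $R$ is of type $W^{(j)}$. By (c), $d(W^{(j)})=d_j$, and $e_a\in W^{(j)}_{\ell_j(a)}+\la L$ if $v$ is adapted. Lemma \ref{one} gives the stated bounds for the degrees in $s$. This suffices, since the positive vectors $(a_i)_i$ are Zariski dense.
\end{proof}

\begin{sblem}\label{lower}
The homogeneous part of degree $d_n$ of $\omega(y,0)$ has the form $p(y)\omega_\infty$, and there is $\varepsilon>0$ such that $|p(y)|\ge\varepsilon\,t^d$ on $\Sigma$.
\end{sblem}

\begin{proof}
We work at $q=0$. There $U=\exp(-N_y/\la)$ with $N_y=\sum_iy_iN_i$, and the $Y_j$ are commuting gradings of $L$. Write $N_i=\sum_kN_{i,k}$, where $N_{i,k}$ has degree $-k_j$ for $Y_j$. By \ref{facts} (a) and (b), $N_i$ preserves every $W^{(j)}$, and lowers it by $2$ if $j\ge i$. So only those $k\in\Z^n$ occur for which $k_j\ge0$ for all $j$ and $k_j\ge2$ for $j\ge i$.

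Let $\mathfrak n$ be the finite dimensional $\C$-vector space spanned by the $N_{i,k}$. Its elements lower $W$ by $2$, so they are nilpotent. By Lemma \ref{lift}, there is a polynomial $\Omega$ on $\mathfrak n$ with $\Omega(0)=\omega_0$ such that $\Omega(R)$ is a Pl\"ucker vector of $\exp(-R/\la)L$. Put
$$\beta=\prod_jt_j^{Y_j/2},\qquad \tilde N=\beta N_y\beta^{-1}.$$
The element $\beta$ normalizes $\mathfrak n$, and it fixes $\omega_0$ by (\ref{trace}). Hence uniqueness gives
\begin{equation}\label{equiv}
\omega(y,0)=\Omega(N_y)=\beta^{-1}\Omega(\tilde N),
\end{equation}
and $\Omega(\beta^{-1}R\beta)=\beta^{-1}\Omega(R)$ holds for each homogeneous part of $\Omega$. If $R\in\mathfrak n$ is of type $W$, Lemma \ref{one} (1) shows that the part of degree $d_n$ of $\Omega$ takes at $R$ a value $c(R)\omega_\infty$ with $c(R)\ne0$. The function $c$ is continuous on the set of such $R$.

Put $s_j=t_j^{-1/2}$. Then
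$$\tilde N=\sum_{i,k}\Bigl(\prod_{j<i}s_j^{k_j}\prod_{j\ge i}s_j^{k_j-2}\Bigr)N_{i,k}$$
is a polynomial in $s$. We claim that it is of type $W$ for every $s\in[0,1]^n$.

This can be checked on $\gr^W$ and modulo $\la$. So we may assume $s_n=0$ and $\la=0$. Let $J=\{j_1<\dots<j_e\}$ be the set of $j$ with $s_j=0$, and put $a_i=\prod_{j\ge i,\,j\notin J}s_j^{-2}$. In the notation of \ref{facts} (d), $\tilde N$ is the conjugate of $\hat N_1+\dots+\hat N_e$ by $\prod_{j\notin J}s_j^{-Y_j}$. This sum is the lowering operator of the diagonal $\SL(2)$, whose grading is $Y_n$. This proves the claim.

By compactness, $|c(\tilde N)|\ge\varepsilon>0$ on $\Sigma$. Finally, $[\La_W]$ has the basis $\la^iu_a$ with $\ell_n(a)<i\le M$. By (\ref{trace}),
$$\beta^{-1}\omega_\infty=\prod_{j,a}t_j^{-\ell_j(a)(M-\ell_n(a))/2}\;\omega_\infty=t^d\omega_\infty .$$
So (\ref{equiv}) gives $p(y)=c(\tilde N)\,t^d$.
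\end{proof}

\begin{sbprop}\label{lattice}
Fix a complement $Z$ of $[\La_W]$ in $Q$. On $\Sigma$, after shrinking $X$, the following hold.

{\rm (1)} $[UL]$ is the graph of a linear map $\phi:[\La_W]\to Z$. We have $\phi\in\cB_\Sigma$ and $\phi\to0$.

{\rm (2)} Let $z_a\in Z$ be the element congruent to $Ue_a$ modulo $[UL]$. If $v$ is adapted, then $t^{-\ell(a)}z_a\in\cB_\Sigma$.
\end{sbprop}

\begin{proof}
By Lemma \ref{upper} and Lemma \ref{mono}, $t^{-d}\omega$ belongs to $\cB_\Sigma$ and differs from $t^{-d}\omega(y,0)$ by $o(1)$. A monomial $y^\alpha$ of $\omega(y,0)$ of total degree less than $d_n$ satisfies $t^{-d}y^\alpha\le1/t_n\to0$. Hence
$$t^{-d}\omega=t^{-d}p(y)\,\omega_\infty+o(1).$$
Use a basis of $Q$ which is the union of bases of $[\La_W]$ and $Z$. Let $\tau$ be the coefficient of $\omega_\infty$ in $t^{-d}\omega$. By Lemma \ref{lower}, $\tau$ is bounded away from zero, so $1/\tau\in\cB_\Sigma$. The other coefficients tend to $0$. Therefore $[UL]$ is a graph, and the entries of $\phi$ are, up to sign, quotients by $\tau$ of some of these other coefficients. This proves (1).

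If $v$ is adapted, Lemma \ref{upper} and Lemma \ref{mono} give $t^{-d-\ell(a)}\,\omega\wedge Ue_a\in\cB_\Sigma$. We have $\omega\wedge Ue_a=\omega\wedge z_a$, whose component in $\omega_\infty\wedge Z$ is $t^d\tau\,\omega_\infty\wedge z_a$. This proves (2).
\end{proof}

\section{Proofs of theorems}

\subsection{A one-sided estimate}

\begin{sbpara}
Let $\cA$ be the Banach algebra of absolutely convergent Laurent series on $|\la|=1$. Let $\cA_{\ge0}$, $\cA_{\le0}$, $\cA_{<0}$ be the subspaces defined by the signs of the exponents. From now on $L$ denotes $\cA_{\ge0}^r$. This does not change the quotient $Q$. We regard admissible lattices as the corresponding closed subspaces of $\cA^r$ between $\la^ML$ and $\la^{-M}L$. The notation $UL$ keeps its meaning, because the $R_j$ are entire in $\la$. We lift $Z$ to a space of Laurent polynomials.

Put
$$G=v^\dagger v,\qquad H=v(0)^*v(0),$$
where $v(0)$ means $v|_{\la=0}$. Thus $H$ is the matrix of $h$ in a holomorphic frame of $\bar E$. At each point of $X\smallsetminus D$, we have $v\in\GL_r(\cA_{\ge0})$ and $v^\dagger\in\GL_r(\cA_{\le0})$, and the value of $v^\dagger$ at $\infty$ is $v(0)^*$.
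\end{sbpara}

\begin{sblem}\label{C}
Put $C=GU^{-1}$. As a function with values in the matrices over $\cA$, we have $C\in\cB_\Sigma$ and $C\to S$ on $\Sigma$.
\end{sblem}

\begin{proof}
Since $S$ is invariant under the monodromy of $f$, we have $(N_j/\la)^\dagger S=S\,(N_j/\la)$. Hence (\ref{flat}) gives
$$C=A^\dagger S\,P,\qquad P=\exp\Bigl(-\sum_jy_jN_j/\la\Bigr)\,A\,U_1^{-1}\cdots U_n^{-1}.$$
The factor $A^\dagger$ is antiholomorphic on $X$ and equals $1$ at $q=0$. The factor $P$ is a polynomial in $y$ with holomorphic coefficients. By (\ref{res}), on $X_j$ we have
$$A\,U_1^{-1}\cdots U_j^{-1}=\exp\Bigl(\sum_{i\le j}y_iN_i/\la\Bigr)A.$$
So $P$ does not depend on $y_1,\dots,y_j$ there. Also $P(y,0)=1$. Now apply Lemma \ref{mono} with $k=0$.
\end{proof}

\begin{sblem}\label{birk}
There is a unique $\Gamma\in\GL_r(\cA_{\le0})$ with $\Gamma(\infty)=1$ and $S\La_W=\Gamma L$. In particular,
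$$\cA^r=S\la\La_W\oplus\cA_{\le0}^r .$$
\end{sblem}

\begin{proof}
Modify the bundle $\cV$ of \ref{twistor} at $\la=0$, replacing the lattice $L$ by $\La_W$. The new bundle is filtered, with graded pieces $\gr_k\cV\otimes\cO(-k)$. These are trivial by (e). Since $H^1(\bP^1,\cO)=0$, the new bundle is trivial.

A basis of its global sections is a matrix $\Phi$ such that $\Phi L=\La_W$ and such that $S\Phi$ is holomorphic and invertible on $\bP^1\smallsetminus\{0\}$. Choose the basis so that $\Gamma=S\Phi$ has the value $1$ at $\infty$. The decomposition is the image under $\Gamma$ of $\cA^r=\la L\oplus\cA^r_{\le0}$. Uniqueness follows from $\cA_{\ge0}\cap\cA_{\le0}=\C$.
\end{proof}

\begin{sbpara}\label{proj}
Regard $\phi$ of Proposition \ref{lattice} as a map $\la\La_W\to[\La_W]\to Z\subset\cA^r$. Then $\la UL=(1+\phi)(\la\La_W)$. Consider the bounded operator
$$\la\La_W\oplus\cA^r_{\le0}\to\cA^r\;;\qquad(x,x')\mapsto C(1+\phi)x+x'.$$
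By Proposition \ref{lattice} (1) and Lemma \ref{C}, it belongs to $\cB_\Sigma$ and converges in norm to $(x,x')\mapsto Sx+x'$. The limit is invertible by Lemma \ref{birk}. So, near $q=0$, the operator is invertible, and its inverse belongs to $\cB_\Sigma$ and converges.

Let $\Pi$ be the second component of the inverse. Since $CU=G$, we obtain the following. The projection $\Pi$ of $\cA^r$ onto $\cA_{\le0}^r$ along $\la GL$ belongs to $\cB_\Sigma$, and it converges to the projection along $\la\Gamma L$.
\end{sbpara}

\begin{sbprop}\label{oneside}
Assume $v$ is adapted, and let $\Delta$ be the diagonal matrix with entries $t^{\ell(a)}$. Then $H=B\Delta$ with $B,B^{-1}\in\cB_\Sigma$.
\end{sbprop}

\begin{proof}
The vector $v^{-1}v(0)e_a$ belongs to $e_a+\la L$. Applying $G$, we see that $v^\dagger v(0)e_a$ is congruent to $Ge_a$ modulo $\la GL$. It also belongs to $\cA^r_{\le0}$. Since $Ue_a\equiv z_a$ modulo $\la UL$, we obtain
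$$v^\dagger v(0)e_a=\Pi(Ge_a)=\Pi(Cz_a).$$
The constant term of the left hand side is $He_a$. By \ref{proj}, Lemma \ref{C} and Proposition \ref{lattice} (2), we have $t^{-\ell(a)}He_a\in\cB_\Sigma$. That is, $B=H\Delta^{-1}\in\cB_\Sigma$.

By (\ref{trace}), $\det\Delta=1$. The function $\log|\det v|$ is harmonic in $\la$, and $\det G=\det C$. Hence
$$\log\det B=2\log|\det v(0)|=\frac1{2\pi}\int_0^{2\pi}\log|\det C(e^{i\vartheta})|\,d\vartheta .$$
This has a finite limit by Lemma \ref{C}. So $B^{-1}$ is bounded, and belongs to $\cB_\Sigma$.
\end{proof}

\begin{sbpara}
We prove Theorem \ref{thm2} and Theorem \ref{thm1}.

By Proposition \ref{oneside} and Lemma \ref{crit}, the conditions of \ref{defgood} hold on $\Sigma$ in an adapted frame. They are invariant under holomorphic changes of frame, so they hold on $\Sigma$ in every frame. The same applies to each ordering of $q_1,\dots,q_n$. This proves Theorem \ref{thm2}.

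For a variation of Hodge structure, take a frame of $\bar E$ which is a union of frames of the $\bar E^p$. Then $H$ is block diagonal, and Theorem \ref{thm1} follows.
\end{sbpara}

\subsection{On Theorem \ref{thm3} and Theorem \ref{thm4}}

\begin{sbpara}
We prove Theorem \ref{thm3}. Here we use one frame $v$ for all sectors. This is allowed, because \ref{proj} does not require $v$ to be adapted.

Put $K=v(0)^{-1}v$. Its value at $\la=1$ expresses the frame $v(1)$ of $\bar V$ in the frame $v(0)$ of $\bar E$. We have $K^\dagger\in\GL_r(\cA_{\le0})$, $K^\dagger(\infty)=1$ and $K^\dagger L=GL$. Hence $\la K^\dagger e_a\in\la GL$ and $\la e_a-\la K^\dagger e_a\in\cA^r_{\le0}$. That is,
$$\la K^\dagger e_a=\la e_a-\Pi(\la e_a).$$
By \ref{proj}, $K^\dagger\in\cB_\Sigma$ and $K^\dagger\to\Gamma$ on $\Sigma$.

The matrix $\Gamma$ is determined by $S$ and $W$, and these do not depend on the ordering of the coordinates. Therefore $K(1)$ belongs to $\cB$, and has the invertible limit $\Gamma^\dagger(1)$ as $q\to0$ in $X\smallsetminus D$. Hence $K(1)^{-1}\in\cB$ as well. The origin was an arbitrary point of $D$. So $K(1)$ has an invertible limit at every point of $D$, and extends to a continuous invertible matrix on $X$. This proves Theorem \ref{thm3}.
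\end{sbpara}

\begin{sbpara}
We prove Theorem \ref{thm4}.

Outside $D$, the Hodge decomposition identifies $F^p/F^{p'}$ isometrically with $E'=\bigoplus_{p\le k<p'}E^k$. Let $\theta'$ be the sum of the components of the Higgs field which appear in (iii). The holomorphic structure of $F^p/F^{p'}$ is $\bar\partial_E+(\theta')^*$. So the $(1,0)$-part of its Chern connection is $\partial_E-\theta'$.

Take a frame of $\bar V$ compatible with $\bar F$, and the induced frame of $\bigoplus_k\bar E^k$. The matrix of Theorem \ref{thm3} is then block unitriangular. Let $K'$ be its part with indices $p\le k<p'$. Then $K',(K')^{-1}\in\cB$. Let $H'$ and $\Theta$ be the matrices of $h$ and $\theta'$ on $E'$. In the induced frame of $\bar F^p/\bar F^{p'}$, the metric has the matrix $(K')^*H'K'$, which satisfies \ref{defgood} (i). The connection matrix is
$$(K')^{-1}\bigl((H')^{-1}\partial H'-\Theta\bigr)K'+(K')^{-1}\partial K'.$$
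By Theorem \ref{thm1}, all terms except the one containing $\Theta$ have coefficients in $\cB$ in the Poincar\'e coframe.

If (iii) holds, $\Theta$ is holomorphic on $X$, and we obtain (ii). Clearly (ii) implies (i). If (i) holds, $\Theta$ is bounded for the Poincar\'e metric. Since $\Theta$ is a logarithmic holomorphic form and $(dq_j/q_j)(\delta_j)=y_j$ is unbounded, its residues vanish. This gives (iii).

For $\bar V$ itself, (iii) says that all $R_j$ vanish at $\la=0$. By \ref{facts} (b), applied to each ordering of the coordinates, this is equivalent to their vanishing at $\la=1$, that is, to the triviality of the local monodromy. This proves Theorem \ref{thm4}.
\end{sbpara}

\begin{thebibliography}{99}

\bibitem{BKK}{\sc Burgos Gil, J. I., Kramer, J., K\"uhn, U.},
{\em Arithmetic characteristic classes of automorphic vector bundles},
Doc. Math. {\bf 10} (2005), 619--716.

\bibitem{CK}{\sc Cattani, E., Kaplan, A.},
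{\em Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure},
Invent. Math. {\bf 67} (1982), 101--115.

\bibitem{CKS}{\sc Cattani, E., Kaplan, A., Schmid, W.},
{\em Degeneration of Hodge structures},
Ann. of Math. {\bf 123} (1986), 457--535.

\bibitem{De}{\sc Deng, Y.},
{\em On the nilpotent orbit theorem of complex variations of Hodge structure},
Forum Math. Sigma {\bf 11} (2023).

\bibitem{Du}{\sc Dubrovin, B.},
{\em Geometry and integrability of topological-antitopological fusion},
Comm. Math. Phys. {\bf 152} (1993), 539--564.

\bibitem{GG}{\sc Green, M., Griffiths, P.},
{\em Positivity of vector bundles and Hodge theory},
Internat. J. Math. {\bf 32} (2021).

\bibitem{K}{\sc Kato, K.},
{\em On SL(2)-orbit theorems},
Kyoto J. Math. {\bf 54} (2014), 841--861.

\bibitem{KP}{\sc Kerr, M., Pearlstein, G.},
{\em Naive boundary strata and nilpotent orbits},
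Ann. Inst. Fourier {\bf 64} (2014), 2659--2714.

\bibitem{Ko}{\sc Koll\'ar, J.},
{\em Subadditivity of the Kodaira dimension: fibers of general type},
Adv. Stud. Pure Math. {\bf 10} (1987), 361--398.

\bibitem{M1}{\sc Mochizuki, T.},
{\em Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure},
J. Differential Geom. {\bf 62} (2002), 351--559.

\bibitem{M2}{\sc Mochizuki, T.},
{\em Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I, II},
Mem. Amer. Math. Soc. {\bf 185} (2007), nos. 869, 870.

\bibitem{MVZ}{\sc M\"oller, M., Viehweg, E., Zuo, K.},
{\em Stability of Hodge bundles and a numerical characterization of Shimura varieties},
J. Differential Geom. {\bf 92} (2012), 71--151.

\bibitem{Mu}{\sc Mumford, D.},
{\em Hirzebruch's proportionality theorem in the non-compact case},
Invent. Math. {\bf 42} (1977), 239--272.

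\bibitem{P}{\sc Peters, C.},
{\em A criterion for flatness of Hodge bundles over curves and geometric applications},
Math. Ann. {\bf 268} (1984), 1--19.

\bibitem{Sc}{\sc Schmid, W.},
{\em Variation of Hodge structure: the singularities of the period mapping},
Invent. Math. {\bf 22} (1973), 211--319.

\bibitem{Si}{\sc Simpson, C.},
{\em Harmonic bundles on noncompact curves},
J. Amer. Math. Soc. {\bf 3} (1990), 713--770.

\bibitem{St}{\sc Stewart, G. W.},
{\em On scaled projections and pseudoinverses},
Linear Algebra Appl. {\bf 112} (1989), 189--193.

\bibitem{Z}{\sc Zucker, S.},
{\em Remarks on a theorem of Fujita},
J. Math. Soc. Japan {\bf 34} (1982), 47--54.

\end{thebibliography}
\end{document}
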